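\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bz}{\mathbb Z}
\newcommand{\bq}{\mathbb Q}
\newcommand{\br}{\mathbb R}
\newcommand{\aaa}{\mathbb A}
\newcommand{\ddd}{\mathbb D}
\newcommand{\G}{\mathcal G}
\newcommand{\W}{\mathcal W}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}
\title{Green functions of Ricci-flat K3 surfaces at singular points
and at fixed points of symplectic automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For any K\"ahlerian K3 surface with Du Val singularities, we compute the Green
function of the Ricci-flat metric on disjoint degree zero cycles of singular points.
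It is a theta integral of the periods. This gives exact values of the Green function
of Yau's metric on non-singular K3 surfaces with finite symplectic automorphism groups.
For the Fermat quartic, a difference of two values is $\log 2/(4\pi^2)$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Nikulin \cite{Nik4} used lattice theory to classify the degenerations of codimension one
of K\"ahlerian K3 surfaces with a finite symplectic automorphism group. These surfaces,
their degenerations and their quotients carry Ricci-flat metrics. The periods determine
the metric, but only through an existence theorem. We show that the lattice data which
describe the degenerations also give exact values of the Green function $G$ of the metric.

Our main result is Theorem \ref{th:main} in Section \ref{sec:formula}. Let
$p_1,\dots,p_4$ be four singular points, of any types, of a Ricci-flat K3 orbifold of
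volume one. Then
$$
G(p_1,p_3)-G(p_1,p_4)-G(p_2,p_3)+G(p_2,p_4)=\frac1{32\pi}
\int_{SL_2(\bz)\backslash\mathbb H}\frac{y^{3/2}\,\Theta}{\eta^{24}}\,d\mu ,
$$
where $\Theta$ is a theta series of the K3 lattice. The formula holds for all periods.

In Section \ref{sec:periods}, we recall what we need about periods and metrics. In Section
\ref{sec:formula}, we state the formula and consider the example of Kummer surfaces. In
Section \ref{sec:pde}, we show that both sides satisfy one differential equation on the
period space, which has no smooth non-zero automorphic solutions. In Section
\ref{sec:degen}, we compare the two sides at degenerations and finish the proof.

In Section \ref{sec:sympl}, we apply the formula to non-singular K3 surfaces with finite
symplectic automorphism groups. For the quartics $f_1(x_0,x_1)=f_2(x_2,x_3)$ the answer
turns out to be the same as for a flat torus. See Theorem \ref{th:quartic}. For the Fermat
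quartic we get the number $\log2/(4\pi^2)$. See Corollary \ref{cor:fermat}.

We do not know an earlier exact evaluation of such values for a compact Ricci-flat metric
which is not flat. For the non-compact Gibbons--Hawking metrics, the Green function was found
by Page \cite{Page}; see also Atiyah \cite{At}. K3 metrics were studied numerically in
\cite{HW}, and constructions starting from degenerate limits are given in \cite{KTZ} and
\cite{FXY}. Theta integrals of the kind we use are due to Harvey and Moore \cite{HM} and
Borcherds \cite{Bor}. The shape of our formula is suggested by physics: by string duality,
such integrals of $1/\eta^{24}$ with a quartic polynomial should give four-point couplings
for strings on K3. See Kiritsis, Obers and Pioline \cite{KOP}, and Lin, Shao, Wang and Yin
\cite{LSWY}, who also give differential equations for these couplings. For curves of genus
two, Pioline \cite{Pi} identified the Kawazumi--Zhang invariant with a theta integral by
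means of a Laplace equation and degenerations. Our plan of proof is similar.

We do not compute the metric itself, or $G$ at arbitrary points. For the individual values
$G(p,p')$ at singular points we have only a Conjecture. See Section \ref{sec:conj}.

\section{Periods and Ricci-flat metrics of K3 orbifolds, according to
\cite{KT}, \cite{Kob}, \cite{An2}}
\label{sec:periods}

Let $L=L_{K3}$ be the even unimodular lattice of signature $(3,19)$. A {\it root} is an
element of square $-2$. By \cite[Theorem 1.14.4]{Nik3}, any two primitive embeddings into
$L$ of a negative definite even lattice of rank at most $10$ differ by an element of $O(L)$.

For a real quadratic space $W$ of signature $(3,k)$, we denote by $\Gr(W)$ the symmetric
space of positive $3$-planes $P\subset W$. We normalize its metric so that for $k=1$ it is
the hyperbolic space $H^3$ of curvature $-1$. We write $\lambda_P$ for the orthogonal
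projection of $\lambda$ to $P$, and $|\lambda_P|$ for its length. For $P\in\Gr(L_\br)$, we
denote by $R(P)$ the finite system of roots orthogonal to $P$.

A {\it K3 orbifold} $Y$ is a compact complex surface with Du Val singularities whose minimal
resolution $\widetilde Y$ is a K3 surface, together with a Ricci-flat orbifold K\"ahler form
$\omega$. A {\it marking} is an isometry $H^2(\widetilde Y,\bz)\cong L$. The {\it period
plane} $P$ is spanned by $[\omega]$ and the real and imaginary parts of the holomorphic
$2$-form. The singular points of $Y$ correspond to the irreducible components of $R(P)$.

\begin{theorem}[\cite{KT}, \cite{Kob}, \cite{An2}; see also \cite{OO}]
\label{th:known}
\leavevmode

(a) Every $P\in\Gr(L_\br)$ is the period plane of a marked K3 orbifold $Y_P$ of volume one.
The Riemannian orbifold $Y_P$, with its singular points labelled by the components of $R(P)$,
depends only on $P$. It is hyperk\"ahler, and it is a marked K3 orbifold with period plane
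$P$ for each of its parallel complex structures.

(b) The metric depends smoothly on $P$ as long as $R(P)$ is constant.

(c) $Y_P$ is continuous in $P$ in the Gromov--Hausdorff sense. In particular, its diameter is
locally bounded on $\Gr(L_\br)$.

(d) On a fixed K3 surface, let nef and big classes $\omega_t$ tend to a nef and big class
$\omega_0$. Then the corresponding Ricci-flat orbifold metrics converge smoothly on compact
sets disjoint from the curves orthogonal to $\omega_0$.
\end{theorem}

For K\"ahler classes $\omega_t$, part (d) is also a case of \cite[Theorem 1.6]{CT}. The
general case follows by a diagonal argument.

We put $\Delta=\tr\Hess$. The {\it Green function} of $Y$ is defined by
$$
-\Delta G(p,\cdot)=\delta_p-\frac1{\vol Y},\qquad \int_YG(p,\cdot)=0 ,
$$
where $\delta_p$ is the unit mass at $p$. We extend $G$ bilinearly to pairs of $0$-cycles with
disjoint supports. The product $\sqrt{\vol Y}\;G$ does not change when the metric is scaled.
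If $\vol Y=1$, then
\begin{equation}
|G(p,p')|\le \mathrm{const}\cdot d(p,p')^{-2},
\label{eq:LY}
\end{equation}
where the constant depends only on a bound for the diameter. This follows from the heat kernel
estimates of \cite{LY}, whose proofs apply to orbifolds.

\section{The general formula, and the example of Kummer surfaces}
\label{sec:formula}

Let $p_1,\dots,p_4$ be different singular points of $Y_P$. Choose a root $\delta_i$ in the
component of $R(P)$ which corresponds to $p_i$. These roots generate a primitive sublattice
$4A_1$. Indeed, otherwise $\frac12\sum\delta_i$ would be a root joining the four components.
All such quadruples are equivalent under $O(L)$. So we fix one, and put
$$
T=\langle\delta_1,\dots,\delta_4\rangle^\perp_L,\qquad \G=\Gr(T_\br).
$$
The lattice $T$ has signature $(3,15)$. Let $\Gamma\subset O(L)$ be the subgroup which fixes
all $\delta_i$. Let $\G'\subset\G$ be the open set where the $\delta_i$ lie in four different
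components of $R(P)$. Let $\G^\circ\subset\G'$ be the open set where $R(P)=\{\pm\delta_i\}$,
so that $Y_P$ has four nodes and no other singularities. On $\G'$ we have the function
$$
C(P)=G_{Y_P}(p_1-p_2,\ p_3-p_4).
$$

For $\tau=x+iy$ in the upper half plane and $q=e^{2\pi i\tau}$, we put
\begin{gather*}
h(\lambda)=\bigl((\lambda\cdot\delta_1)^2-(\lambda\cdot\delta_2)^2\bigr)
\bigl((\lambda\cdot\delta_3)^2-(\lambda\cdot\delta_4)^2\bigr),\\
e_P(\lambda)=q^{-\lambda^2/2}\,e^{-2\pi y|\lambda_P|^2},\qquad
\Theta(\tau,P)=\sum_{\lambda\in L}h(\lambda)\,e_P(\lambda).
\end{gather*}
Here $h$ is a harmonic polynomial of degree $4$ on $P^\perp$. By \cite[Theorem 4.1]{Bor},
$y^{3/2}\Theta$ transforms under $SL_2(\bz)$ with weight $(19-3)/2+4=12$. We define
\begin{equation}
\Phi(P)=\int_{\mathcal F}\frac{y^{3/2}\,\Theta(\tau,P)}{\eta(\tau)^{24}}\,d\mu,
\qquad d\mu=\frac{dx\,dy}{y^2},
\label{eq:Phi}
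\end{equation}
where $\mathcal F$ is the usual fundamental domain, and we integrate over $x$ first.

Write $\eta^{-24}=\sum_{n\ge-1}c(n)q^n=q^{-1}+24+\cdots$. Then
\begin{equation}
\Phi(P)=\Phi_0(P)+\sum_{\lambda^2\ge-2}h(\lambda)\,c(\lambda^2/2)
\int_1^\infty e^{-2\pi y|\lambda_P|^2}\frac{dy}{\sqrt y},
\label{eq:series}
\end{equation}
where $\Phi_0$ is the integral over $y\le1$ and is smooth on $\G$. We have
$c(n)=e^{O(\sqrt n)}$ and $\lambda^2\le|\lambda_P|^2$, and the number of terms with
$|\lambda_P|\le t$ grows polynomially in $t$. So, after omitting finitely many terms, the
series converges with all derivatives near any point of $\G$. The integral in
\eqref{eq:series} differs from $1/(\sqrt2\,|\lambda_P|)$ by a smooth function. Thus near any
$P_0\in\G$ we have
\begin{equation}
\Phi(P)=\sum_{\lambda\in R(P_0)}\frac{h(\lambda)}{\sqrt2\,|\lambda_P|}
+\text{a smooth function},
\label{eq:poles}
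\end{equation}
where terms with $h(\lambda)=0$ are omitted. If $P_0\in\G'$, then $h$ vanishes on $R(P_0)$.
Hence $\Phi$ is smooth on $\G'$.

\begin{theorem}
\label{th:main}
For any K3 orbifold $Y$ with period plane $P$ and any four different singular points of $Y$,
$$
\sqrt{\vol Y}\ \,G(p_1-p_2,\ p_3-p_4)=\frac{\Phi(P)}{32\pi}.
$$
More generally, let $D=\sum a_ip_i$ and $D'=\sum b_ip_i$ be cycles of singular points which
have degree zero and disjoint supports, and let $\delta_i$ be a root of $p_i$. Then
$\sqrt{\vol Y}\;G(D,D')$ is given by the same formula with
$$
h(\lambda)=\Bigl(\sum a_i(\lambda\cdot\delta_i)^2\Bigr)
\Bigl(\sum b_i(\lambda\cdot\delta_i)^2\Bigr).
$$
\end{theorem}

The second statement follows from the first by bilinearity. The choice of the $\delta_i$ does
not matter, since the Weyl group of $R(P)$ fixes $P$ and is transitive on the roots of each
component.

In Sections \ref{sec:pde} and \ref{sec:degen} we prove that $C$ is a constant multiple of
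$\Phi$. The following example gives the constant.

\begin{lemma}
\label{lem:16}
Let $N\subset L$ be a primitive negative definite sublattice of rank $16$ which contains the
$\delta_i$. Assume that $\kappa^2\le-2$ for all non-zero $\kappa\in N^*$. Then for $P\perp N$,
$$
\frac{\Theta(\tau,P)}{\eta(\tau)^{24}}=\sum_{\nu\in(N^\perp)^*}m(\nu)\,e_P(\nu),
$$
where $m(\nu)$ is the sum of $h(\kappa)$ over all $\kappa\in N^*$ with $\kappa^2=-2$ and
$\nu+\kappa\in L$.
\end{lemma}

\begin{proof}
The series $\sum h(\kappa)q^{-\kappa^2/2}$ over the cosets of $N$ in $N^*$ are modular forms
of weight $8+4=12$, and their span is invariant under $SL_2(\bz)$. They are all $O(q)$. So
their quotients by $\eta^{24}$ are holomorphic on a compact modular curve, and are constant.
\end{proof}

Let $A$ be a flat $4$-torus and $Y=A/\{\pm1\}$. We identify the $16$ nodes with
$A[2]=H_1(A,\bz/2)$, and denote the exceptional curves by $E_s$. We recall from \cite{Nik1}
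the following facts. The natural map $\pi_*:H_2(A,\bz)\to L$ multiplies the form by $2$ and
has a primitive image. Let $K$ be its orthogonal complement. The non-zero $\kappa\in K^*$ with
$\kappa^2\ge-2$ are the $\pm E_s$ and the vectors $\frac12\sum_{s\in\Pi}\pm E_s$, where
$\Pi\subset A[2]$ is an affine plane. If $\Pi$ has direction $\langle u,u'\rangle$, then
$\frac12\pi_*\xi+\kappa\in L$ exactly when $\xi\equiv u\wedge u'\bmod 2$.

Let $p_1,\dots,p_4$ form an affine plane with direction $\Pi_0$. On the non-zero elements of
$\Pi_0$ we put
$$
\varepsilon(p_3-p_1)=1,\qquad\varepsilon(p_4-p_1)=-1,\qquad\varepsilon(p_2-p_1)=0.
$$
The $16$ vectors attached to a plane $\Pi$ have $h=\varepsilon(a)$ if $\Pi$ contains exactly
two of the $p_i$ and their difference is $a$. Otherwise they have $h=0$. If $\Pi$ contains
exactly two of the $p_i$, then one parallel plane contains the other two. So Lemma
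\ref{lem:16} holds for $N=K$ with
\begin{equation}
m(\tfrac12\pi_*\xi)=
\begin{cases}
32\,\varepsilon(a)&\text{if }\xi\equiv a\wedge u\bmod2,\ \ 0\ne a\in\Pi_0,\ \ u\notin\Pi_0,\\
0&\text{otherwise.}
\end{cases}
\label{eq:m}
\end{equation}

\begin{lemma}
\label{lem:const}
If $C=c\,\Phi$ on $\G'$ for a constant $c$, then $c=1/(32\pi)$.
\end{lemma}

\begin{proof}
Take the torus $A$ whose lattice has an orthogonal basis $u_1,\dots,u_4$ of lengths
$1,\ell,1,1$, and let $\ell\to\infty$. Then $\vol Y=\ell/2$. Take $p_1=0$, $p_2=u_2/2$,
$p_3=u_1/2$, $p_4=(u_1+u_2)/2$.

At the nodes, $G_Y(p,p')=2G_A(0,p-p')$. At a non-zero point of $A[2]$ with $u_2$-coordinate
$t\in\{0,\frac12\}$, the Fourier expansion gives
$G_A(0,\cdot)=\frac\ell2(t^2-t+\frac16)+O(1)$. Hence
$G_Y(p_1-p_2,p_3-p_4)=\ell/2+O(1)$, and $C\sim\ell^{3/2}/(2\sqrt2)$.

Write $\xi=(n,n')\in\bz^3\times\bz^3$, where $n'$ consists of the coordinates at
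$u_2\wedge u_j$. Then
$$
|e_P(\tfrac12\pi_*\xi)|=\exp\bigl(-\pi y(|n|^2+\ell^2|n'|^2)/(2\ell)\bigr),
$$
and $e_P$ is positive for $n'=0$. Since $m(0)=0$, the function
$\ell^{-3/2}y^{3/2}\Theta/\eta^{24}$ is bounded on $\mathcal F$, uniformly for $\ell\ge1$.
Only $n'=0$ contributes to its limit. For $n'=0$, \eqref{eq:m} gives $m=32$ on three of the
eight classes $n\bmod2$, and $m=0$ on the others. So the limit is
$32\cdot\frac38\cdot2^{3/2}$. Since $\mathcal F$ has area $\pi/3$, we get
$\Phi\sim8\sqrt2\,\pi\,\ell^{3/2}$. The ratio is $1/(32\pi)$.
\end{proof}

\section{A differential equation on the period space}
\label{sec:pde}

Let $P\in\G$ have an orthonormal basis $e_1,e_2,e_3$. Let $w\in T_\br$ be orthogonal to $P$,
with $w^2=-1$. Replacing $e_i$ by $e_i\cosh t+w\sinh t$, we get a geodesic $P_i(t)$. We denote
its tangent vector by $e_i\otimes w$, and put
$$
(\Delta_wf)(P)=\sum_{i=1}^3\frac{d^2}{dt^2}\Big|_{t=0}f(P_i(t)).
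$$
This is the Laplacian at $P$ of the totally geodesic subspace $\Gr(P\oplus\br w)\cong H^3$.
We call such subspaces {\it slices}. We consider the equation
\begin{equation}
\Delta_wf=-f\quad\text{for all $P$ and $w$.}
\label{eq:E}
\end{equation}

Let $\lambda\in L_\br$, $\rho=|\lambda_P|$ and $s=\lambda\cdot w$. Then
$\Delta_w\rho^2=2\rho^2+6s^2$, and the gradient of $\rho^2$ along the slice has square
$4\rho^2s^2$. It follows that $1/\rho$ satisfies \eqref{eq:E}, and that
\begin{equation}
y^{-1/2}(\Delta_w+1)e^{-2\pi y\rho^2}=
-8\pi\frac{\partial}{\partial y}\Bigl[y^{3/2}\Bigl(s^2-\frac1{4\pi y}\Bigr)
e^{-2\pi y\rho^2}\Bigr].
\label{eq:lower}
\end{equation}

\begin{proposition}
\label{prop:Phi}
The function $\Phi$ satisfies \eqref{eq:E} on $\G'$.
\end{proposition}

\begin{proof}
The vector $w$ is orthogonal to the $\delta_i$. So, by \cite[Theorem 4.1]{Bor},
$$
\Psi(\tau)=\frac{y^{3/2}}{\eta^{24}}\sum_{\lambda\in L}h(\lambda)
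\Bigl((\lambda\cdot w)^2-\frac1{4\pi y}\Bigr)e_P(\lambda)
$$
has weight $2$, and the form $\Psi\,d\tau$ is invariant. By \eqref{eq:lower}, the integrand of
$(\Delta_w+1)\Phi$ is a constant multiple of $d(\Psi\,d\tau)$. By Stokes' theorem, its
integral is a multiple of $\lim_{y\to\infty}\int_0^1\Psi\,dx$. Only $\lambda$ with
$\lambda^2\ge-2$ and $h(\lambda)\ne0$ contribute. They have $\lambda_P\neq0$, so the limit is
zero.
\end{proof}

The next statement is the main geometric step.

\begin{proposition}
\label{prop:C}
The function $C$ is smooth and satisfies \eqref{eq:E} on $\G^\circ$.
\end{proposition}

\begin{proof}
Smoothness follows from Theorem \ref{th:known}(b). Let $g=\langle\ ,\ \rangle$ be the metric
of $Y=Y_P$. Let $I_1,I_2,I_3$ be its complex structures, with K\"ahler forms
$\omega_i=g(I_i\cdot,\cdot)$ in the classes $\sqrt2\,e_i$. Let $\alpha=g(J\cdot,\cdot)$ be the
harmonic form in the class $\sqrt2\,w$. It is anti-self-dual. So $J$ commutes with all $I_i$,
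and there is a function $k\ge0$ with $J^2=-k$ and $\alpha^2=-k\,\omega_i^2$.

{\it Variation of the metric.} Along $P_i(t)$ we can keep the complex structure $I_i$. The
Ricci-flat form $\omega_i(t)$ has class $[\omega_i]\cosh t+[\alpha]\sinh t$ and satisfies
$\omega_i(t)^2=\omega_i^2$. Its first derivative at $t=0$ is a closed primitive $(1,1)$-form,
so it is $\alpha$. Let $d_i^c=\sqrt{-1}(\bar\partial-\partial)$ for $I_i$. Differentiating
again, we get
$$
\ddot\omega_i=\omega_i+dd_i^c\varphi,\qquad \Delta\varphi=2k-2 .
$$
The function $\varphi$ is the same for $i=1,2,3$.

For a closed real $(1,1)$-form $\beta$ on $(Y,I_i)$, put $b=\beta(\cdot,I_i\cdot)$ and
$$
B_\beta(u,v)=\int du\wedge d_i^cv\wedge\beta=
\int\bigl(\tfrac12(\tr b)\,g-b\bigr)(\nabla u,\nabla v).
$$
For $\beta=\omega_i,\ \alpha,\ dd_i^c\varphi$, the tensor $b$ is respectively
$$
g,\qquad -g(I_iJ\cdot,\cdot),\qquad \Hess\varphi+\Hess\varphi(I_i\cdot,I_i\cdot).
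$$

{\it Variation of the Green function.} Let $\sigma,\sigma'$ be smooth $4$-forms with integral
zero. Let $c_i(t)$ be their pairing by the Green function of $\omega_i(t)$. Thus
$c_i(t)=B_{\omega_i(t)}(u(t),v(t))$, where $B_{\omega_i(t)}(u(t),\chi)=\int\chi\sigma$ and
$B_{\omega_i(t)}(v(t),\chi)=\int\chi\sigma'$ for all functions $\chi$. At $t=0$, the functions
$u,v$ (up to constants) and the number $c_0=\int\langle\nabla u,\nabla v\rangle$ do not depend
on $i$. The formula for the second derivative of an inverse operator gives
\begin{equation}
\ddot c_i=2\int\langle\nabla\dot u,\nabla\dot v\rangle-B_{\ddot\omega_i}(u,v),
\qquad \nabla\dot u=-\mathrm{pr}(I_iJ\nabla u),
\label{eq:second}
\end{equation}
and similarly for $\dot v$. Here $\mathrm{pr}$ is the $L^2$-projection to the space
$\mathcal E$ of gradient fields.

The spaces $\mathcal E$, $I_1\mathcal E$, $I_2\mathcal E$, $I_3\mathcal E$ are mutually
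orthogonal, since the $\omega_i$ are closed. Their sum is the space of all $L^2$ vector
fields. Indeed, a $1$-form orthogonal to them is killed by $d^*$ and $d^+$, so it is harmonic,
and $b_1(Y)=0$. Since $\alpha$ is coclosed, $J\nabla u$ is orthogonal to $\mathcal E$.
Therefore the first terms in \eqref{eq:second} add up, over $i=1,2,3$, to
\begin{equation}
2\int\langle J\nabla u,J\nabla v\rangle=2\int k\,\langle\nabla u,\nabla v\rangle .
\label{eq:first}
\end{equation}
Next, $\Hess\varphi+\sum_i\Hess\varphi(I_i\cdot,I_i\cdot)=(\Delta\varphi)g$. Hence
$$
\sum_iB_{\ddot\omega_i}(u,v)=3c_0+2\int\Delta\varphi\,\langle\nabla u,\nabla v\rangle
-2\int\Hess\varphi(\nabla u,\nabla v).
$$
Integrating the divergence of
$\langle\nabla\varphi,\nabla u\rangle\nabla v+\langle\nabla\varphi,\nabla v\rangle\nabla u
-\langle\nabla u,\nabla v\rangle\nabla\varphi$, we get
\begin{gather*}
2\int\Hess\varphi(\nabla u,\nabla v)=\int\Delta\varphi\,\langle\nabla u,\nabla v\rangle
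+\mathcal R,\\
\mathcal R=\int\langle\nabla\varphi,\nabla u\rangle\,\sigma'
+\int\langle\nabla\varphi,\nabla v\rangle\,\sigma .
\end{gather*}
Thus $\sum_iB_{\ddot\omega_i}(u,v)=c_0+2\int k\langle\nabla u,\nabla v\rangle-\mathcal R$.
The unknown function $k$ cancels against \eqref{eq:first}, and
$$
\ddot c_1+\ddot c_2+\ddot c_3=-c_0+\mathcal R .
$$

Now let $\sigma$ be a difference of two positive bumps of mass one concentrating at $p_1$ and
$p_2$, and let $\sigma'$ be the same for $p_3$ and $p_4$. Off the diagonal, the Green function
is smooth in the two points and $t$. So the left side tends to $\Delta_wC$, and $c_0$ tends to
$C$. The field $\nabla u$ stays bounded on the support of $\sigma'$, and $\nabla v$ on the
support of $\sigma$. Finally, $\nabla\varphi$ vanishes at a singular point, since it is
invariant under the local group. So $\mathcal R\to0$.
\end{proof}

\begin{proposition}
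\label{prop:liouville}
A smooth $\Gamma$-invariant solution $f$ of \eqref{eq:E} on $\G$ is zero.
\end{proposition}

\begin{proof}
Consider the form $Q=\sqrt2\,(z_1^2+z_2^2+z_3^2)-z_4^2-\dots-z_7^2$ over $\bq(\sqrt2)$. Its
signatures at the two real places are $(3,4)$ and $(0,7)$. Its trace to $\bq$ has signature
$(3,11)$. By the Hasse--Minkowski theorem this rational form embeds into $T_\bq$, since it
does so over $\br$ and the codimension is at least $3$. Let $W\subset T_\br$ be the summand of
signature $(3,4)$. The group $O(Q,\bz[\sqrt2])$ acts discretely and cocompactly on $\Gr(W)$.
Extend its elements by the identity on the rational orthogonal complement. Then a torsion free
subgroup of finite index lies in $\Gamma$. So $f$ descends to a compact quotient of $\Gr(W)$.

On this quotient, denote by $\nabla_{ia}$ the covariant derivative along $e_i\otimes w_a$,
where $w_1,\dots,w_4$ is an orthonormal basis of $P^\perp\cap W$. Put $f_{ia}=\nabla_{ia}f$.
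Equation \eqref{eq:E} says that $\sum_i\nabla_{ia}f_{ib}=-\delta_{ab}f$. The curvature of the
Grassmannian gives
$$
\nabla_{ia}\nabla_{jb}f_{lc}-\nabla_{jb}\nabla_{ia}f_{lc}=
\delta_{ab}(\delta_{jl}f_{ic}-\delta_{il}f_{jc})
+\delta_{ij}(\delta_{bc}f_{la}-\delta_{ac}f_{lb}).
$$
Put $t_{ij}=\sum_b\nabla_{jb}f_{ib}$. Setting $l=i$, $c=b$ and summing over $i,b$, we get
$$
\sum_i\nabla_{ia}t_{ij}=-f_{ja}+(1-3)f_{ja}+(4-1)f_{ja}=0 .
$$
So $\sum t_{ij}^2$ is the divergence of the vector field with components
$\sum_jt_{ij}f_{ja}$. Its integral vanishes, and $t_{ij}=0$. But $\sum_it_{ii}=-4f$. Thus
$f=0$ on $\Gr(W)$. The same holds for all translates of $W$ by $SO(T_\bq)$, and the union of
the corresponding subspaces is dense in $\G$.
\end{proof}

No growth condition on $f$ was used. So we shall not need to study collapsing metrics.

\section{Degenerations, and the proof of the formula}
\label{sec:degen}

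The set $\G\setminus\G^\circ$ is a locally finite union of {\it walls} $\W=\Gr(v^\perp)$.
Here $v$ is the projection of a root to $T_\bq$, and $v^2<0$. The walls have real codimension
$3$. They correspond to degenerations of codimension one in the sense of \cite{Nik4}. We
denote by $\W^\circ$ the connected open part of $\W$ which lies on no other wall.

Let $S\subset L$ be the primitive sublattice of rank $5$ whose rational span contains $v$ and
the $\delta_i$. Its root system has a basis $\delta_1,\dots,\delta_4,\lambda_0$. Let
$I\subset\{1,2,3,4\}$ be the set of vertices joined to $\lambda_0$. Then $|I|\le3$, and the
Dynkin diagrams for $|I|=0,1,2,3$ are
$$
5\aaa_1,\qquad \aaa_2\oplus3\aaa_1,\qquad \aaa_3\oplus2\aaa_1,\qquad \ddd_4\oplus\aaa_1 .
$$
Every class in the discriminant groups of these root lattices has a representative of square
at least $-5/2$. So a proper even overlattice would have more roots, and $S$ is the root
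lattice. The uniqueness of primitive embeddings now gives:

\medskip
\noindent
$(*)$ If a permutation of $\{1,2,3,4\}$ takes the set $I$ of one wall to that of another (or
the same) wall, then some element of $O(L)$ permutes the $\delta_i$ in this way and takes the
first wall to the second.
\medskip

Let $r$ be the distance to $\W$. Then $\sinh r=|v_P|/\sqrt{-v^2}$, so $\psi=1/\sinh r$
satisfies \eqref{eq:E}. The {\it normal slices} $\Gr(P_0\oplus\br v)$, $P_0\in\W$, fibre $\G$
over $\W$.

\begin{lemma}
\label{lem:bound}
Let $P_0\in\W$ satisfy $P_0^\perp\cap T_\bq=\bq v$. Then $C=O(1/r)$ near $P_0$ on the normal
slice.
\end{lemma}

\begin{proof}
Let $P_n\to P_0$ in the slice, $P_n\ne P_0$, and let $d_n$ be the distance between two of the
nodes of $Y_{P_n}$. By \eqref{eq:LY} and Theorem \ref{th:known}(c), it is enough to show that
$r(P_n)=O(d_n^2)$ along a subsequence. We can assume that $d_n\to0$.

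Multiply the metrics by $d_n^{-2}$, and take one of the two nodes as the base point. Volume
ratios are bounded below by the Bishop--Gromov inequality, and the $L^2$-norm of the curvature
is bounded by the Gauss--Bonnet formula. By the compactness theorem for Einstein orbifolds
(\cite{An1}, \cite{BKN}, \cite{Ba}), a subsequence converges, smoothly outside a finite set,
to a hyperk\"ahler orbifold $Z$ which is asymptotically locally Euclidean of order $4$. The
two nodes converge to two points at distance $1$. They are singular, since their volume
densities are at most $1/2$.

We claim that one of the K\"ahler forms $\omega_i$ of $Z$ is not exact (compare \cite{BH}).
Let $\varrho$ be the radius on the end. Since $\Delta\varrho^2=8+O(\varrho^{-4})$, weighted
Schauder theory gives a function $u$ with $\Delta u=8$ and $\Hess u=2g+O(\varrho^{-7/2})$.
The forms $\beta_i=\omega_i-\frac14dd_i^cu$ are closed, anti-self-dual and
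$O(\varrho^{-7/2})$. Integration along rays gives primitives $O(\varrho^{-5/2})$ on the end.
Suppose that all $\omega_i$ are exact. The end has $b_1=0$, so $\beta_i$ has a global
primitive with this decay. By Stokes' theorem,
$\int|\beta_i|^2=-\int\beta_i\wedge\beta_i=0$. The three equations $\beta_i=0$ add up to
$\Hess u=2g$. So $u$ is strictly convex and has at most one critical point. But each singular
point is critical. This proves the claim.

Thus the region of smooth convergence contains an integral $2$-cycle with a non-zero period.
Transport it to $Y_{P_n}$. We get classes $\gamma_n\in T$ with $\gamma_n^2$ constant, and
$|(\gamma_n)_{P_n}|/d_n^2$ has a finite non-zero limit. These classes are bounded in $T_\br$,
so $\gamma_n=\gamma\ne0$ along a subsequence. Then $\gamma\perp P_0$, so $\gamma\in\bq v$.
Hence $|v_{P_n}|=O(d_n^2)$.
\end{proof}

\begin{lemma}
\label{lem:residue}
For each wall there is a constant $M$, the residue, such that $C-M\psi$ extends smoothly
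across $\W^\circ$.
\end{lemma}

\begin{proof}
On a small punctured ball in a normal slice, $C$ satisfies $(\Delta+1)C=0$. Expand it in
spherical harmonics. The singular solution of degree $l$ grows like $r^{-l-1}$. Its
coefficient is an integral over a fixed sphere, so it depends smoothly on $P_0\in\W^\circ$.
By Lemma \ref{lem:bound}, the coefficients with $l\ge1$ vanish on a dense set, hence
everywhere. Thus $C=M(P_0)\psi+C_1$. On each slice, $C_1$ solves a Dirichlet problem in a
small ball, so $C_1$ is smooth in all variables.

Apply $\Delta_w+1$ to this equality. Since $\psi$ satisfies \eqref{eq:E}, we get
$$
\sum_i dM(e_i\otimes w)\,d\psi(e_i\otimes w)=O(1/r).
$$
Take $w=(w_0+w_1)/\sqrt2$, where $P\oplus\br w_0=P_0\oplus\br v$ and $w_1$ is orthogonal to
this space. Then $d\psi(e_i\otimes w_1)=0$ and $dM(e_i\otimes w_0)=0$. The gradient of $\psi$
is radial, of size about $r^{-2}$. Let $P\to P_0$ in the direction $e\otimes w_0$. We get
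$dM(e\otimes w_1)=0$ for all $e$ and $w_1$. So $M$ is constant on $\W^\circ$.
\end{proof}

\begin{proposition}
\label{prop:nodes}
There is a constant $c$ such that $C=c\,\Phi$ on $\G^\circ$.
\end{proposition}

\begin{proof}
By \eqref{eq:poles}, $\Phi$ also has a constant residue on each wall. Both $C$ and $\Phi$ are
$\Gamma$-invariant, and both change sign under the elements of $O(L)$ which induce the
transposition $(12)$ or $(34)$. By $(*)$, both residues vanish if $I$ is preserved by $(12)$
or by $(34)$. There remain the sets $I=\{i,j\}$ with $i\le2<j$. By $(*)$, the residues of
either function on these walls are $\pm$ one number, and the signs are the same for the two
functions. For $I=\{1,3\}$, exactly eight roots of $S$ have $h\ne0$, and they have $h=1$. So
this residue of $\Phi$ is not zero. Hence, for some $c$, the function $f=C-c\,\Phi$ extends
smoothly across all $\W^\circ$.

Let $\Sigma$ be the union of the pairwise intersections of walls. It has codimension $6$. Let
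$P_0\in\Sigma$. Choose $w\perp P_0$ with $w\cdot v\ne0$ for all walls through $P_0$. The slices
$\Gr(P\oplus\br w)$ with $P\perp w$ fibre a neighbourhood of $P_0$. In the slice through $P_0$,
a small sphere with centre $P_0$ misses the walls. The same holds for the sphere of this radius
with centre $P$ in each nearby slice. Solve the Dirichlet problem for $\Delta+1$ in these balls
with boundary values $f$. We get a smooth function near $P_0$. It equals $f$ on each ball
which misses $\Sigma$, and these balls are dense by a count of dimensions. So $f$ extends to a
smooth solution of \eqref{eq:E} on $\G$. By Proposition \ref{prop:liouville}, $f=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $P\in\G'$ and $Y=Y_P$. Using the Weyl group, we can assume that the $\delta_i$ are classes
of exceptional curves. Let $\zeta$ be the real combination of the exceptional curves which has
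degree $0$ on the $\delta_i$ and degree $1$ on the others. For small $t>0$, the class
$[\omega]+t\zeta$ defines a K3 orbifold $Y_t$ with four nodes. Its period plane
$P_t\in\G^\circ$ tends to $P$. We shall show that $C(P_t)\to C(P)$. Since $\Phi$ is continuous
on $\G'$, Proposition \ref{prop:nodes} and Lemma \ref{lem:const} then give the theorem.

By Theorem \ref{th:known}(d), the metrics converge smoothly on compact subsets of the regular
part $Y^{\rm reg}$. Let $\Omega\subset Y^{\rm reg}$ be the complement of small open balls
around the singular points. Let $u_t=G_{Y_t}(p_1-p_2,\cdot)$ and $u_0=G_Y(p_1-p_2,\cdot)$, each
shifted by a constant so as to vanish at a fixed point of $\Omega$. Put
$$
k_t=\bigl(1+\max_\Omega|u_t|\bigr)^{-1}.
$$
By the maximum principle, $k_tu_t\ge-1$ on the component of $Y_t\setminus\Omega$ containing
$p_1$, $k_tu_t\le1$ on the component containing $p_2$, and $|k_tu_t|\le1$ elsewhere.

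By the Harnack inequality, any sequence $t\to0$ has a subsequence along which $k_t\to k_0$ and
$k_tu_t$ converges smoothly on compact subsets of $Y^{\rm reg}$. The limit is harmonic and is
bounded on one side near each singular point. Its fluxes at these points are those of
$k_0u_0$. By B\^ocher's theorem in the orbifold charts, it equals $k_0u_0$. If $k_0=0$, the
limit is zero, although its absolute value has maximum $1$ on $\Omega$. So $k_0>0$, and
$u_t\to u_0$ on compact subsets of $Y^{\rm reg}$.

For $j=3,4$, the value $u_t(p_j)$ lies between the minimum and the maximum of $u_t$ on any
small sphere of $Y$ around $p_j$. Since $u_0$ is continuous at $p_j$, we get
$u_t(p_j)\to u_0(p_j)$. Also $\vol Y_t\to\vol Y$. Thus $C(P_t)\to C(P)$.
\end{proof}

\section{Non-singular K3 surfaces with finite symplectic automorphism groups}
\label{sec:sympl}

Let a finite group $H$ act symplectically on a K3 surface $X$ and preserve its K\"ahler class.
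Then $Y=X/H$ is a K3 orbifold \cite{Nik2}, and
$G_Y(\bar p,\bar p')=\sum_{\gamma\in H}G_X(p,\gamma p')$. Let $D,D'$ be $H$-invariant cycles
of degree zero with disjoint supports, consisting of points with non-trivial stabilizers. For
their images $\bar D,\bar D'$ we have
\begin{equation}
\sqrt{\vol X}\ G_X(D,D')=|H|^{-1/2}\sqrt{\vol Y}\ G_Y(\bar D,\bar D').
\label{eq:quot}
\end{equation}
So Theorem \ref{th:main} computes $G_X(D,D')$ for every $H$. We make this explicit for the
groups $C_2$ and $Q_8$. We put
$$
\theta_2(q)=\sum_{n\in\bz}q^{(n+1/2)^2},\qquad\theta_3(q)=\sum_{n\in\bz}q^{n^2},\qquad
\theta_4(q)=\sum_{n\in\bz}(-1)^nq^{n^2}.
$$

\medskip
{\bf Case $H\cong C_2$.} The involution has eight fixed points $p_1,\dots,p_8$. It lifts in
two ways to an involution of the complex line bundle with any class $\xi\in H^2(X,\bz)^H$. Let
$I(\xi)$ be the set of $i$ for which a lift acts by $-1$ over $p_i$. It is defined up to
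complement.

\begin{corollary}
\label{cor:inv}
Let $D=\sum a_ip_i$ and $D'=\sum b_ip_i$ have degree zero and disjoint supports. Put
$$
F_I(\tau)=\Bigl(\sum_{i\in I}a_i\Bigr)\Bigl(\sum_{i\in I}b_i\Bigr)\,
\frac{\theta_2^{|I|}\theta_3^{8-|I|}+\theta_2^{8-|I|}\theta_3^{|I|}}
{\eta(\tau)^8\,\eta(2\tau)^8}.
$$
If $P$ is the period plane of $X$, then
$$
\sqrt{\vol X}\ G_X(D,D')=\frac1{32\sqrt2\,\pi}\int_{\mathcal F}y^{3/2}
\sum_{\xi\in H^2(X,\bz)^H}F_{I(\xi)}\,q^{-\xi^2/4}e^{-\pi y|\xi_P|^2}\,d\mu .
$$
\end{corollary}

\begin{proof}
Pull back $\lambda\in H^2(\widetilde Y,\bz)$ to the blow-up of $X$ at the $p_i$. This
identifies $\lambda$ with a pair $(\xi,n)$, where $\xi$ is invariant, $n\in\bz^8$, and the set
of odd $n_i$ is $I(\xi)$ or its complement. Here $n_i=\lambda\cdot\delta_i$ and
$2\lambda^2=\xi^2-\sum n_i^2$. The projection of $\lambda$ to the period plane of $Y$ has
square $|\xi_P|^2/2$. Since $\sum a_i=\sum b_i=0$ and $a_ib_i=0$, the sum of
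$h(\lambda)q^{\sum n_i^2/4}$ over all $n$ with odd set $I$ is
$$
\Bigl(\sum_{i\in I}a_i\Bigr)\Bigl(\sum_{i\in I}b_i\Bigr)\,\theta_2^{|I|}\theta_3^{8-|I|}
\Bigl(4q\frac{d}{dq}\log\frac{\theta_2}{\theta_3}\Bigr)^2 .
$$
By Jacobi's identities, the last factor is $\theta_4^8=\eta(\tau)^{16}/\eta(2\tau)^8$. It
remains to apply Theorem \ref{th:main} and \eqref{eq:quot}.
\end{proof}

\medskip
{\bf Case $H\cong Q_8$.} Let $f_1,f_2$ be binary quartic forms without multiple roots, and let
$$
X:\quad f_1(x_0,x_1)=f_2(x_2,x_3).
$$
We take the Ricci-flat metric in the hyperplane class, so that lines have area $1$ and
$\vol X=2$. Let $p_1,\dots,p_4$ be the points of $X$ with $x_2=x_3=0$. They correspond to the
roots of $f_1$. Consider the elliptic curves $E:u^2=f_1$ and $E':u^2=f_2$, with origins at
ramification points. Let $s_1,\dots,s_4\in E[2]$ be the ramification points over these roots.

\begin{theorem}
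\label{th:quartic}
Let $A=E\times E'$ have the flat product metric in which $E$ has area $4$ and $E'$ has area
$2$. Identify $E$ with $E\times\{0\}$. Then, for any numbering of the points,
$$
G_X(p_1-p_2,\ p_3-p_4)=G_A(s_1-s_2,\ s_3-s_4).
$$
\end{theorem}

\begin{proof}
{\it The quotient.} We can assume that $f_2=x_2^4+2tx_2^2x_3^2+x_3^4$ with $t\ne\pm1$. The maps
$(x_2,x_3)\mapsto(ix_2,-ix_3)$ and $(x_2,x_3)\mapsto(x_3,-x_2)$ generate a symplectic group
$H\cong Q_8$. It fixes the $p_i$. The other points with non-trivial stabilizers are the four
points with $x_0=x_1=0$, and they form one orbit. So $Y=X/H$ has singularities
$4\ddd_4\oplus\aaa_1$.

The map $x\mapsto((x_0:x_1:u),(x_2:x_3:u))$, where $u^2=f_1=f_2$, identifies $X/\{\pm1\}$
birationally with $(E\times E')/\{\pm1\}$. The group $H/\{\pm1\}$ acts on $E'$ and preserves
its holomorphic $1$-form. So it acts by the translations $E'[2]$, and the quotient is
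isomorphic to $E'$. Thus $\widetilde Y$ is the Kummer surface of $E\times E'$.

Let $E_{s,j}$, for $s\in E[2]$ and $j\in E'[2]$, be its $16$ Kummer curves. Let $C_s$ and $O_j$
be the $(-2)$-curves coming from $\{s\}\times E'$ and $E\times\{j\}$. Put $F=\pi_*[E']$ and
$F'=\pi_*[E]$, so that $F\cdot F'=2$. The function $(x_0:x_1)$ gives the elliptic fibration
with fibre class $F=2C_s+\sum_jE_{s,j}$. The curve over the node of $Y$ is the section $O_0$.
The four curves over the image of $p_i$ lie in a fibre and miss $O_0$. So they are $C_{s_i}$
and $E_{s_i,j}$, $j\ne0$. A general plane through the line $x_0=x_1=0$ cuts out an
$H$-invariant curve, whose image on $\widetilde Y$ is a fibre. Hence the K\"ahler class of $Y$
is $\omega=F+\frac12O_0$.

Fix $j_0\neq0$ and take $\delta_i=E_{s_i,j_0}$. We compare $Y$ with the flat orbifold
$Y^\flat=(E\times E')/\{\pm1\}$ with K\"ahler class $\omega^\flat=\frac12F+\frac14F'$, using the
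same roots $\delta_i$. For $Y^\flat$, the areas of $E$ and $E'$ are $1$ and $\frac12$. Both
orbifolds have volume $\frac14$. Their holomorphic $2$-forms have the same class, which lies in
the complex span of $\Lambda=\pi_*(H_1(E,\bz)\otimes H_1(E',\bz))$.

{\it The theta series of $Y$.} Let $N$ be the orthogonal complement of
$\langle F,O_0\rangle\oplus\Lambda$. It has discriminant $16$, so it contains the exceptional
lattice $4D_4$ with index $4$. At each $s\in E[2]$, identify $D_4^*/D_4$ with $E'[2]$ by sending
the weight dual to $E_{s,j}$ to $j$. The sections $O_j$ show that $N/4D_4$ consists of the words
$(j,j,j,j)$. So $N^*/4D_4$ consists of the words with sum zero. Let $a\in H_1(E,\bz)$ and
$u\in H_1(E',\bz)$ be non-zero modulo $2$, and use the same letters for the corresponding
points of order $2$. The element
$$
\tfrac12\pi_*(a\otimes u)+\tfrac12(E_{0,0}+E_{a,0}+E_{0,u}+E_{a,u})\in L
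$$
projects to the word with $u$ at the positions $0,a$ and zero elsewhere. Its coset modulo
$N/4D_4$ has one more word of weight two, with $u$ at the other two positions.

Each non-zero class of $D_4^*/D_4$ has eight shortest vectors. They have square $-1$. Four of
them have product $\pm1$ with a given root, and four have product $0$. So Lemma \ref{lem:16}
applies to $N$, and each of the two words contributes $16\,\varepsilon(a)$. The roots of $4D_4$
contribute nothing. We get
\begin{equation}
\frac{\Theta}{\eta^{24}}=\sum_{z\in U}\ \sum_{\xi\equiv a\otimes u}
32\,\varepsilon(a)\,e_P(z+\tfrac12\pi_*\xi),
\label{eq:same}
\end{equation}
where $U=\langle F,O_0\rangle$, and $\xi$ runs over the elements of
$H_1(E,\bz)\otimes H_1(E',\bz)$ of rank one modulo $2$.

{\it Comparison.} By \eqref{eq:m}, the same formula \eqref{eq:same} holds for $Y^\flat$ with
$U=\langle F,\frac12F'\rangle$. The map $F\mapsto F$, $F+O_0\mapsto\frac12F'$ is an isometry of
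these two hyperbolic planes, and it takes $\omega$ to $\omega^\flat$. So $Y$ and $Y^\flat$ have
the same theta series. By Theorem \ref{th:main}, their Green functions have the same value on
our cycles. For $Y$ this value is $8G_X(p_1-p_2,p_3-p_4)$. For $Y^\flat$ it is twice the value
on the torus with areas $1$ and $\frac12$, which is $8G_A(s_1-s_2,s_3-s_4)$.
\end{proof}

\begin{corollary}
\label{cor:fermat}
Let $G$ be the Green function of the Ricci-flat metric in the hyperplane class on the Fermat
quartic $x_0^4+x_1^4+x_2^4+x_3^4=0$. Let $\zeta^4=-1$ and $z_k=(1:i^k\zeta:0:0)$. Then
$$
G(z_0,z_1)-G(z_0,z_2)=\frac{\log2}{4\pi^2}.
$$
\end{corollary}

\begin{proof}
Here $E=\mathbb C/2\bz[i]$ and $E'=\mathbb C/\sqrt2\,\bz[i]$, with the Euclidean metrics. The
substitution $x_1\mapsto ix_1$ is an isometry of $X$, and of $E$. It permutes the four points
cyclically, and it acts on $E$ with derivative $\pm i$. So we can assume that
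$z_0,z_1,z_2,z_3$ correspond to $0,1,1+i,i\in E$. Apply Theorem \ref{th:quartic} to the cycles
$z_0-z_3$ and $z_1-z_2$. By the cyclic symmetry, the required difference is
$G_A(0,1)-G_A(0,1+i)$. The Fourier expansion of the heat kernel of $A$ gives for it
$$
\frac1{8\pi^2}\int_0^\infty\bigl(\theta_3(q)\theta_4(q)-\theta_4(q)^2\bigr)\,
\theta_3(q^2)^2\,dt,\qquad q=e^{-t}.
$$
We have $\theta_3(q)\theta_4(q)=\theta_4(q^2)^2$ and
$2\theta_3(q^2)^2=\theta_3(q)^2+\theta_4(q)^2$. So the integrand is
$$
\theta_4(q^4)^4-\tfrac12\theta_4(q^2)^4-\tfrac12\theta_4(q)^4 .
$$
By Jacobi's four squares theorem, the Mellin transform of $\theta_4(e^{-t})^4-1$ is
$-8\,\Gamma(s)Z(s)Z(s-1)$, where $Z(s)=\sum_{n\ge1}(-1)^{n-1}n^{-s}$. At $s=1$ it equals
$-4\log2$. Hence our integral is $(\frac14-\frac14-\frac12)(-4\log2)=2\log2$.
\end{proof}

\section{Final remarks and a conjecture}
\label{sec:conj}

Formula \eqref{eq:poles} shows how the Green function detects degenerations. For example, by
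\cite{Nik4} a symplectic involution has two types of degenerations of codimension one,
$\aaa_1$ and $2\aaa_1$. For the type $2\aaa_1$, the quotient acquires one more node, and the
pairing of Corollary \ref{cor:inv} stays smooth. For the type $\aaa_1$, an invariant sphere
through two fixed points shrinks, and the quotient acquires a point $\aaa_3$. If the two points
are $p_1$ and $p_3$, and the sphere has area $\mathcal A$, then Corollary \ref{cor:inv} gives
$$
G_X(p_1-p_2,\ p_3-p_4)=\frac1{4\pi\mathcal A}+\text{a smooth function of the periods}.
$$
The first term is the Green function of the Eguchi--Hanson metric between antipodal points of
its exceptional sphere \cite{Page}. We did not use this value in the proof, so it is an
independent check of the constant $1/(32\pi)$.

Theorem \ref{th:main} determines the numbers $G(p_i,p_j)$ only up to terms of the form
$k_i+k_j$. We expect that the same integral gives each of them.

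\begin{conjecture}
\label{conj}
For any two different singular points $p_1,p_2$ of a K3 orbifold $Y$, the number
$32\pi\sqrt{\vol Y}\;G(p_1,p_2)$ equals the integral \eqref{eq:Phi} with $h(\lambda)$
replaced by
$$
\Bigl((\lambda\cdot\delta_1)^2-\frac1{2\pi y}\Bigr)
\Bigl((\lambda\cdot\delta_2)^2-\frac1{2\pi y}\Bigr).
$$
\end{conjecture}

Theorem \ref{th:main} is the alternating sum of four such identities. Our proof does not give
them separately, because for cycles of non-zero degree equation \eqref{eq:E} acquires an
inhomogeneous term.

\begin{thebibliography}{99}

\bibitem{An1} M.T. Anderson, {\it Ricci curvature bounds and Einstein metrics on compact
manifolds}, J. Amer. Math. Soc. 2 (1989), 455--490.

\bibitem{An2} M.T. Anderson, {\it The $L^2$ structure of moduli spaces of Einstein metrics on
$4$-manifolds}, Geom. Funct. Anal. 2 (1992), 29--89.

\bibitem{At} M.F. Atiyah, {\it Green's functions for self-dual four-manifolds}, Adv. Math.
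Suppl. Stud. 7A (1981), 129--158.

\bibitem{Ba} S. Bando, {\it Bubbling out of Einstein manifolds}, Tohoku Math. J. 42 (1990),
205--216 and 587--588.

\bibitem{BKN} S. Bando, A. Kasue, H. Nakajima, {\it On a construction of coordinates at infinity
on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. 97 (1989),
313--349.

\bibitem{BH} O. Biquard, H.-J. Hein, {\it The renormalized volume of a $4$-dimensional
Ricci-flat ALE space}, J. Differential Geom. 123 (2023).

\bibitem{Bor} R.E. Borcherds, {\it Automorphic forms with singularities on Grassmannians},
Invent. Math. 132 (1998), 491--562.

\bibitem{CT} T.C. Collins, V. Tosatti, {\it K\"ahler currents and null loci}, Invent. Math. 202
(2015), 1167--1198.

\bibitem{FXY} J. Fu, Y. Xiao, S.-T. Yau, {\it Explicit Ricci-flat metrics on Kummer K3
surfaces}, arXiv:2610.11077.

\bibitem{HM} J.A. Harvey, G. Moore, {\it Algebras, BPS states, and strings}, Nuclear Phys. B 463
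(1996), 315--368.

\bibitem{HW} M. Headrick, T. Wiseman, {\it Numerical Ricci-flat metrics on K3},
arXiv:hep-th/0506129.

\bibitem{KTZ} S. Kachru, A. Tripathy, M. Zimet, {\it K3 metrics}, arXiv:2006.02435.

\bibitem{KOP} E. Kiritsis, N.A. Obers, B. Pioline, {\it Heterotic/type II triality and
instantons on $K_3$}, arXiv:hep-th/0001083.

\bibitem{Kob} R. Kobayashi, {\it Moduli of Einstein metrics on a K3 surface and degeneration of
type I}, Adv. Stud. Pure Math. 18-II (1990), 257--311.

\bibitem{KT} R. Kobayashi, A.N. Todorov, {\it Polarized period map for generalized K3 surfaces
and the moduli of Einstein metrics}, Tohoku Math. J. 39 (1987), 341--363.

\bibitem{LY} P. Li, S.-T. Yau, {\it On the parabolic kernel of the Schr\"odinger operator}, Acta
Math. 156 (1986), 153--201.

\bibitem{LSWY} Y.-H. Lin, S.-H. Shao, Y. Wang, X. Yin, {\it Supersymmetry constraints and string
theory on K3}, arXiv:1508.07305.

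\bibitem{Nik1} V.V. Nikulin, {\it On Kummer surfaces}, Math. USSR Izv. 9 (1975), 261--275.

\bibitem{Nik2} V.V. Nikulin, {\it Finite automorphism groups of K\"ahler K3 surfaces}, Trans.
Moscow Math. Soc. 38 (1980), 71--135.

\bibitem{Nik3} V.V. Nikulin, {\it Integral symmetric bilinear forms and some of their
applications}, Math. USSR Izv. 14 (1980), 103--167.

\bibitem{Nik4} V.V. Nikulin, {\it Degenerations of K\"ahlerian K3 surfaces with finite
symplectic automorphism groups}, arXiv preprint, March 2014; Izv. Math. 79 (2015).

\bibitem{OO} Y. Odaka, Y. Oshima, {\it Collapsing K3 surfaces, tropical geometry and moduli
compactifications of Satake, Morgan--Shalen type}, MSJ Memoirs 40, 2021.

\bibitem{Page} D.N. Page, {\it Green's functions for gravitational multi-instantons}, Phys.
Lett. B 85 (1979), 369--372.

\bibitem{Pi} B. Pioline, {\it A theta lift representation for the Kawazumi--Zhang and Faltings
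invariants of genus-two Riemann surfaces}, J. Number Theory 163 (2016), 520--541.

\end{thebibliography}

\end{document}
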